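\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Conformal measures of the exponential function]{The conformal measures and ergodic components of the exponential function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all locally finite conformal measures of $e^z$, and of $\lambda e^z$ for every $\lambda>1/e$. Above the critical exponent the extremal measures are indexed by orbits in Devaney's Knaster-like continuum, and each is of type III$_1$. For the exponent $2$ this identifies the ergodic components of Lebesgue measure, which Lyubich showed to be non-ergodic. For hyperbolic entire functions of finite order, subject to a summability condition, the same method shows that the extremal measures above the critical exponent form a circle. As an application we find all gauge invariant KMS weights for the geometric potential on the $C^*$-algebras of these exponential maps.
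\end{abstract}

\maketitle

\section{Introduction}

Sullivan brought conformal measures into holomorphic dynamics in \cite{Su}, and Denker and Urba\'nski placed them in a general framework in \cite{DU}. Let $f$ be an entire function with Julia set $J$. We call a non-zero Borel measure $m$ on $J$ \emph{$t$-conformal} when it is finite on bounded sets and
\begin{equation}\label{conf}
m(f(A))=\int_A|f'|^t\,dm
\end{equation}
for every Borel set $A$ on which $f$ is injective. For transcendental functions most work has concerned a single exponent, the Hausdorff dimension $h$ of the radial Julia set, cf. \cite{UZ1}, \cite{UZ2}, \cite{MU}, \cite{BKZ2}. Thomsen showed in \cite{Th1} that $\lambda e^z$, $0<\lambda<1/e$, has $t$-conformal measures for every $t>h$ as well, and that they are dissipative. His construction passes to subsequences, and it does not tell how many such measures there are or where they live. For Markov shifts Shwartz later represented the conformal measures of a transient potential by a Martin boundary, \cite{Sh}, but for a given system this boundary still has to be found.

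The classification problem contains an older one, because Lebesgue measure is $2$-conformal. Sullivan asked if $e^z$ is ergodic with respect to Lebesgue measure. Ghys, Goldberg and Sullivan proved that the associated equivalence relation is recurrent, \cite{GGS}, and Rees and Lyubich showed that almost every orbit accumulates only on the orbit of $0$ and at infinity, \cite{Re}, \cite{Ly}. Lyubich also answered the question: $e^z$ is not ergodic, and each ergodic component has measure zero, \cite[Theorem 1.1]{Ly}. To our knowledge the components have not been identified.

This paper solves both problems for $f(z)=\lambda e^z$, $\lambda>1/e$. The answer involves the set
\begin{equation}\label{dev}
\left\{z\in\mathbb C:\ 0\le \im f^n(z)\le\pi\ \text{ for all } n\ge0\right\},
\end{equation}
which Devaney compactified to an indecomposable continuum in \cite{De}. Remove from \eqref{dev} its fixed point and the orbit of $0$, and call the rest $\Lambda$. The set $B$ of $f$-orbits in $\Lambda$ is a compact subset of a torus. Let $\ell(w)=\log(w/\lambda)$ be the principal branch of $f^{-1}$ and put $z^+=\re z+i|\im z|$. We show that when $t>h$ the limit
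\begin{equation}\label{omega}
\omega(z)=\lim_{n\to\infty}\ell^n\left(f^n(z)^+\right)
\end{equation}
exists and lies in $\Lambda$ almost everywhere, for every $t$-conformal measure. For each orbit $\xi\in B$ there is exactly one normalised $t$-conformal measure $m_\xi$ concentrated on $\omega^{-1}(\xi)$, and the formula
$$
m=\int_B m_\xi\,d\nu(\xi)
$$
gives a bijection between the $t$-conformal measures $m$ and the non-zero finite measures $\nu$ on $B$. This is Theorem \ref{mainE}. Since $h<2$, it follows that \emph{the ergodic components of Lebesgue measure are the sets $\omega^{-1}(\xi)$}.

The method also applies to a hyperbolic entire function of finite order, for every $t>h$ such that
\begin{equation}\label{sum}
\sum_{f(z)=w_0}(1+|z|)^{\epsilon-t}\,|f'(z)|^{-t}<\infty\quad\text{for some } \epsilon>0 \text{ and some } w_0\in J.
\end{equation}
Here the extremal measures always form a circle, which records the speed of escape to infinity (Theorem \ref{mainH}). This gives all conformal measures of all hyperbolic exponential maps, including those considered in \cite{Th1}. It also gives the ergodic components of Lebesgue measure on the Julia set of a hyperbolic map $\lambda\sin z$, where non-ergodicity is due to McMullen, \cite{Mc}. The parabolic parameter $\lambda=1/e$ and the other non-hyperbolic exponential maps are not treated.

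We obtain the measures as limits of normalised Green measures, as in \cite{Th1}. The main new ingredient is Proposition \ref{shadow}: a backward orbit chosen at random with the conformal weights stays, in the mean, at bounded distance from the backward orbit under the single map $\ell$. The passage from there to uniqueness and integral representation adapts familiar ideas from Martin boundary theory, namely Harnack comparison and the last exit decomposition. In the final section we show that the measures $m_\xi$ are of type III$_1$ when $\lambda>1/e$, and we translate the results into statements about KMS weights.

\section{Conformal measures}\label{sec2}

We treat two cases side by side.
\begin{enumerate}
\item[(E)] $f(z)=\lambda e^z$ with $\lambda>1/e$. The points $a_n=f^n(0)$ increase to infinity and $J=\mathbb C$, \cite{BR}. We set $P=\{a_0,a_1,a_2,\dots\}$.
\item[(H)] $f$ is a transcendental entire function of finite order which is hyperbolic, meaning that the closure of the forward orbits of the singular values is a compact subset of the Fatou set. We let $P$ be the union of this compact set with its bounded complementary components.
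\end{enumerate}
In case (H) the maximum principle shows that $P$ is a forward invariant compact subset of the Fatou set. It has at least two points, since a transcendental function with only one singular value omits that value. Moreover, when $R$ is large, $f$ is a universal covering from each component of $\{|f|>R\}$ onto $\{|w|>R\}$. The Fatou components are simply connected, so $J$ meets every large circle $|z|=R$. See \cite{EL} for the last two facts.

In both cases $\Omega=\mathbb C\setminus P$ is a hyperbolic domain, $f^{-1}(\Omega)$ is a proper subset of $\Omega$, and $f:f^{-1}(\Omega)\to\Omega$ is a covering. We use the \emph{blowing-up property}: when $U$ is an open set meeting $J$ and $K\subseteq\Omega$ is compact, $K\subseteq f^N(U)$ for some $N$, \cite[Lemma 2.2]{Ba}. Set $X=J\cap\Omega$. The radial Julia set $J_r$ consists of the points in $X$ whose orbit returns infinitely often to some compact subset of $X$. A sequence \emph{tends to infinity} in a locally compact space when it eventually leaves every compact subset.

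Put $\delta(z)=\dist(z,P)$ and let $q$ be the length metric $|dz|/\delta(z)$ on $\Omega$. Its closed balls are compact, and $\log\delta$ is $1$-Lipschitz for $q$. In case (E) we set $d=q$. In case (H) we let $d$ be the length metric $|dz|/(\delta(z)\log(e+|z|))$. The symbols $\lesssim$ and $\asymp$ denote inequality and equality up to positive constant factors. These factors, and the constants $C$ and $c$, may depend on $f$, on $t$ and on the function $g$ chosen below.

In case (E) we need some more notation. For $n\ge1$ set
$$
\Delta_n=a_1a_2\cdots a_n,\qquad r_n=\tfrac12\dist(a_n,P\setminus\{a_n\}),\qquad U_n=\{w:|w-a_n|\le r_n\}.
$$
Then $r_n\asymp a_n$ and $a_n\lesssim\Delta_n\lesssim a_n^2$. For $1\le j\le n$ let $\psi_{n,j}$ be the $j$'th iterate of the principal branch of $\log(w/\lambda)$ on the half-plane $\re w>a_{n-1}$. It is univalent, its image lies in the strip $|\im z|<\pi/2$, and when $j<n$ the image also lies in the right half-plane. By the Koebe distortion theorem,
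\begin{equation}\label{koebe}
|\psi_{n,j}'(w)|\asymp\frac1{a_n\cdots a_{n-j+1}},\qquad
|\psi_{n,j}(w)-a_{n-j}|\asymp\frac{|w-a_n|}{a_n\cdots a_{n-j+1}}\lesssim\frac{|w-a_n|}{a_n}
\end{equation}
for $w\in U_n$. We write $\psi_n=\psi_{n,n}$.

\begin{lemma}\label{noatom}
The set $\bigcup_{n\ge0}f^{-n}(P)$ is a null set for every conformal measure $m$.
\end{lemma}
\begin{proof}
Only case (E) needs an argument. The set is the countable grand orbit of $0$, so it suffices to show that $m(\{0\})=0$. Since $f$ is $2\pi i$-periodic, so is $m$, by \eqref{conf}. The points $a_n+2\pi ik$ in $U_n$ therefore have mass $\Delta_n^t\,m(\{0\})$. By \eqref{koebe} their images under $\psi_n$ have mass $\asymp m(\{0\})$ and lie in a bounded set independent of $n$. Their number tends to infinity with $n$, and the claim follows.
\end{proof}

\begin{lemma}\label{lattice}
Let $m$ and $m'$ be $t$-conformal measures which are not proportional. There are mutually singular $t$-conformal measures $m_1\le m$ and $m_1'\le m'$.
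\end{lemma}
\begin{proof}
The density $u=dm/d(m+m')$ is not essentially constant, and $u\circ f=u$ almost everywhere by \eqref{conf}. Choose $c$ such that $\{u>c\}$ and $\{u<c\}$ both have positive measure for $m+m'$. Restrict $m$ to the first set and $m'$ to the second.
\end{proof}

\begin{lemma}\label{distortion}
Let $T>0$. Consider a path in $\Omega$ from $w$ to $w'$ of $d$-length at most $T$, and a lift of it under $f^n$, $n\ge1$, going from $z$ to $z'$. Then
$$
\frac{\delta(w)}{|(f^n)'(z)|}\asymp\frac{\delta(w')}{|(f^n)'(z')|}\qquad\text{and}\qquad q(z,z')\lesssim1,
$$
with constants depending on $T$. When $z$ is confined to a compact subset of $X$, the distance $|z-z'|$ tends to $0$ as $n\to\infty$, uniformly over all such paths and lifts.
\end{lemma}
\begin{proof}
Define $c_w:\mathbb D\to\Omega$ by $c_w(u)=w+\delta(w)u$, except that in case (H) we take $c_w(u)=w\exp(\frac u2\log|w|)$ when $|w|$ is large. On $|u|\le\frac12$ the pull-back of $d$ by $c_w$ is uniformly comparable to $|du|$, and $|c_w'|/\delta(c_w)$ varies by a bounded factor. The lifts of $c_w$ under $f$ are univalent. For the second kind of chart this follows from the universal covering property. Their images are simply connected subsets of $\Omega$. Hence every lift $\psi$ of $c_w$ under $f^n$ is univalent and omits $P$, and $f^{n-1}$ is injective on $\psi(\mathbb D)$.

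Koebe's theorems give $|\psi'(u)|\asymp|\psi'(0)|$ and $|\psi'(u)|\le8\delta(\psi(u))$ for $|u|\le\frac12$. This proves the two estimates for short paths, and in general by subdivision. It also shows that the derivative of the inverse branch, measured from $d$ to the Euclidean metric, varies by a bounded factor along the path. So $|z-z'|\lesssim|\psi'(0)|$, where $\psi$ is the lift of $c_w$ with $\psi(0)=z$. Now $f^{n-1}$ is injective on the disc with centre $z$ and radius $|\psi'(0)|/4$. If the last assertion failed, all iterates of $f$ would be injective on some disc meeting $J$, contrary to the blowing-up property.
\end{proof}

For $t\in\mathbb R$ let $Lu(w)=\sum_{f(z)=w}|f'(z)|^{-t}u(z)$ be the Ruelle operator. A $t$-conformal measure satisfies
\begin{equation}\label{dual}
\int u\cdot(v\circ f^n)\,dm=\int v\,L^nu\,dm
\end{equation}
for all Borel functions $u,v\ge0$. Fix a non-negative $g\in C_c(\Omega)$ which is positive at some point of $J$. In case (E) we take it with support in the open left half-plane. For $w\in\Omega$ define the \emph{Green measure} $\gamma_w$, and two functions $G$ and $H$, by
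$$
\int u\,d\gamma_w=\sum_{n=0}^\infty L^nu(w),\qquad G(w)=\int g\,d\gamma_w,\qquad H(w)=\delta(w)^tG(w).
$$

\begin{lemma}\label{harnack}
\begin{enumerate}
\item[a)] For every compact $K\subseteq\Omega$ there is a constant $C_K$ such that $\gamma_w(K)\le C_KG(w)$ for all $w\in\Omega$, and $m(K)\le C_K\int g\,dm$ for all $t$-conformal measures $m$.
\item[b)] $H(w')\le Ce^{Cd(w,w')}H(w)$ for all $w,w'\in\Omega$.
\item[c)] If $G$ is finite at one point, the series $\sum_nL^ng$ converges uniformly on compact subsets of $\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
The blowing-up property gives $1_K\le C_KL^Ng$ for some $N$, and a) follows. By Lemma \ref{distortion} there is for each $T$ a compact set $K\subseteq\Omega$ such that
$$
\delta(w')^tL^ng(w')\lesssim\delta(w)^tL^n1_K(w)
$$
for all $n\geq 1$ when $d(w,w')\le T$. After enlarging $K$ this holds for $n=0$ as well. Together with a) this gives c), and also b) when $d(w,w')\le1$. The general case of b) follows by subdividing a path.
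\end{proof}

Part a) holds for every non-negative $g\in C_c(\Omega)$ which is positive somewhere on $J$. It follows that $G>0$, that conformal measures have support $J$, and that finiteness of $G$ does not depend on $g$. We call $t$ \emph{transient} when $G$ is finite. For such $t$, a $t$-conformal measure $m$ and compact sets $K,K'\subseteq X$ we have
$$
\sum_nm\left(K\cap f^{-n}(K')\right)=\int_{K'}\gamma_w(K)\,dm(w)<\infty .
$$
Hence
\begin{equation}\label{leave}
f^n(z)\to\infty\ \text{ in } X\ \text{ for $m$-almost every } z .
\end{equation}
The next proposition is proved by standard arguments, cf. \cite{Su}, \cite{DMNU}.

\begin{prop}\label{critical}
Assume that there is an $s$-conformal measure $m_0$. Then every $t>s$ is transient. If $m_0$ is concentrated on $J_r$, there are no $t$-conformal measures for $t<s$, and every $s$-conformal measure is a multiple of $m_0$.
\end{prop}
\begin{proof}
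Let $K=\supp g$. The derivative of $f$ in the hyperbolic metric of $\Omega$ is the ratio of the hyperbolic densities of $f^{-1}(\Omega)$ and $\Omega$. It exceeds $1$, and on $K\cap f^{-1}(\Omega)$ it exceeds some $1+c>1$. So $|(f^n)'(z)|\gtrsim(1+c)^k$ when $n$ is the $k$'th return time of $z\in K$ to $K$. For the function $G$ with exponent $t>s$ we get
$$
\int_KG\,dm_0=\int g(z)\sum_n1_K(f^n(z))\,|(f^n)'(z)|^{s-t}\,dm_0(z)<\infty .
$$
Thus $t$ is transient.

Let $m_0$ be concentrated on $J_r$. By \eqref{leave} the exponent $s$ is not transient, so the first part excludes conformal measures of smaller exponent. For the uniqueness it suffices, by Lemma \ref{lattice}, to show that no $s$-conformal measure $m$ is singular to such a measure $m_0$. Let $z\in J_r$, and let $n_j$ be the times at which its orbit visits a suitable compact set. Koebe's theorems give radii $\rho_j\asymp|(f^{n_j})'(z)|^{-1}\to0$ such that $f^{n_j}$ is injective with bounded distortion on the disc $D_j$ with centre $z$ and radius $\rho_j$. Its image lies in a fixed compact set and contains a disc of fixed radius about $f^{n_j}(z)$. Hence $m(D_j)\asymp\rho_j^s\asymp m_0(D_j)$. If $m\perp m_0$, this contradicts the Besicovitch differentiation theorem.
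\end{proof}

\section{The orbit space associated with a logarithm}

We define a space $Y$, a map $\ell:Y\to Y$, a continuous map $z\mapsto z^+$ on $\mathbb C$ and a metric $D$ as follows.
\begin{enumerate}
\item[(E)] $Y=\{\im y\ge0\}\setminus P$, \ $\ell(y)=\log|y/\lambda|+i\arg y$ with $\arg y\in[0,\pi]$, \ $z^+=\re z+i|\im z|$, and $D$ is the length metric $|dz|/(1+\delta(z))$ on $\mathbb C$.
\item[(H)] $Y=[0,\infty[$, \ $\ell(y)=\log(1+y/2)$, \ $z^+=\log\log(e+|z|)$, and $D$ is the Euclidean metric.
\end{enumerate}
In both cases $z\mapsto z^+$ restricts to a proper map $X\to Y$, and $\ell$ is a homeomorphism of $Y$ onto a closed subset of $Y$.

There is an attracting fixed point $p$ of $\ell$ such that $\ell^n\to p$ uniformly on compact subsets of $Y$. In case (H) it is $p=0$. In case (E) it is $p=y\cot y+iy$, where $y\in\,]0,\pi[$ solves $\lambda=(y/\sin y)e^{-y\cot y}$. The Schwarz lemma gives $|\ell'(p)|=1/|p|<1$ and convergence on the open upper half-plane. Since $f$ has no real fixed point, every real point of $Y$ is mapped into $\mathbb R+\pi i$ by an iterate of $\ell$, so the convergence extends to $Y$.

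Let $[y]$ be the grand orbit of $y\in Y\setminus\{p\}$ under $\ell$. Linearisation at $p$ identifies the space $\mathbb T$ of these grand orbits with the torus $\mathbb C^*/p^{\mathbb Z}$ in case (E), and with the circle $]0,\infty[\,/2^{\mathbb Z}$ in case (H). Set
$$
\Lambda=\bigcap_{n\ge0}\ell^n(Y)\setminus\{p\},\qquad B=\{[y]:y\in\Lambda\}\subseteq\mathbb T .
$$
In case (E) this is the set $\Lambda$ from the introduction. In case (H) we have $\Lambda=\,]0,\infty[$, and $B$ is the whole circle. We write an element $\xi\in B$ as a sequence $(\zeta_n)_{n\in\mathbb Z}$ with $\ell(\zeta_{n+1})=\zeta_n$. The indexing is unique up to a shift. Since $\ell^n(\zeta_n)=\zeta_0\neq p$, the points $\zeta_n$ tend to infinity in $Y$ as $n\to\infty$.

\begin{lemma}\label{limits}
Let $y_j\to\infty$ in $Y$ and $[y_j]\to\xi$ in $\mathbb T$. Then $\xi=(\zeta_n)$ belongs to $B$, and there are integers $N_j\to\infty$ such that $\ell^{N_j-n}(y_j)\to\zeta_n$ for every $n\in\mathbb Z$. The set $B$ is compact and non-empty, and it is the set of limit points of $[w^+]$ as $w\to\infty$ in $X$.
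\end{lemma}
\begin{proof}
Let $W$ be a relatively compact linearising neighbourhood of $p$ with $\ell(W)\subseteq W$. Choose $v_j\in W$ with $[v_j]=[y_j]$ and $v_j\to\zeta_0\ne p$. For large $j$ we have $y_j\notin W$, and hence $v_j=\ell^{N_j}(y_j)$ with $N_j>0$. Suppose that $N_j\ge n$ for large $j$ and that $\ell^{N_j-n}(y_j)\to\zeta_n$ in $Y$. As $y_j\to\infty$, we must have $N_j>n$ for large $j$. Since $\ell$ is a closed embedding, $\ell^{N_j-n-1}(y_j)$ converges to a point $\zeta_{n+1}$ with $\ell(\zeta_{n+1})=\zeta_n$. The first assertion follows by induction.

Conversely, when $(\zeta_n)\in B$ and $n$ is large, $\zeta_n=w_n^+$ for some $w_n\in X$. In case (H) this is because $J$ meets all large circles. So $B$ is the stated set of limit points, and is therefore compact and non-empty.
\end{proof}

Given $(\zeta_n)\in B$ and $T>0$, consider the closed sets
$$
V_n(T)=\{z\in\mathbb C:\ D(z^+,\zeta_n)\le T\}.
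$$

\begin{lemma}\label{good}
There is an infinite set $I\subseteq\mathbb N$ such that $D(\zeta_n,p)\to\infty$ along $I$, and such that for every $T$ the sets $V_n(T)$, for $n\in I$ large, are compact subsets of $\Omega$ of bounded $d$-diameter. In case (E) we have in addition that $\delta(\zeta_n)\to\infty$ along $I$, that $\delta\asymp\delta(\zeta_n)$ on $V_n(T)$, and that $V_n(T)$ has Euclidean diameter $\lesssim\delta(\zeta_n)$. The constants depend on $T$.
\end{lemma}
\begin{proof}
In case (H) the set $V_n(T)$ is an annulus on which $\log\log(e+|z|)$ varies by $2T$, and $I=\mathbb N$ works.

In case (E) suppose that $\delta(\zeta_n)$ is bounded for $n\ge0$. Since $\zeta_n\to p$ as $n\to-\infty$, the real parts of all the $\zeta_n$ are bounded below, and so $\inf_{n\in\mathbb Z}|\zeta_n|>0$. Let $a_k$, $k=k(n)$, be a point of $P$ nearest to $\zeta_n$. As $\zeta_n\to\infty$ in $Y$, we have $|\zeta_n-a_k|/(1+a_k)\to0$. Then $\zeta_{n-k}\to0$ by \eqref{koebe}, a contradiction.

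We can therefore choose $I$ such that $\delta(\zeta_n)\to\infty$ along $I$. The function $\log(1+\delta)$ is $1$-Lipschitz for $D$. Hence $D(\zeta_n,p)\to\infty$, and on the $D$-ball of radius $T$ about $\zeta_n$ we have $\delta\asymp1+\delta\asymp\delta(\zeta_n)$. Since $0\le\im\zeta_n\le\pi$, the remaining assertions follow.
\end{proof}

\subsection{Contraction by the principal logarithm}

In case (E) the map $\ell$ is almost an isometry for $q$ near the points $a_n$, $n\geq 1$. The next lemma shows that its iterates nevertheless contract uniformly from $q$ to $D$.

\begin{lemma}\label{contract}
In case (E) there is a $\kappa<1$ such that $D(\ell^k(y),\ell^k(y'))\le C\kappa^kq(y,y')$ for all $y,y'\in Y$ and all $k\ge0$.
\end{lemma}
\begin{proof}
By reflection, $q(y,y')$ can be computed with paths in $Y$. It is therefore enough to show that
\begin{equation}\label{infin}
|(\ell^k)'(y)|\,\delta(y)\le C\kappa^k\left(1+\delta(\ell^k(y))\right).
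\end{equation}
Put $Q_k(y)=|(\ell^k)'(y)|\,\delta(y)/\delta(\ell^k(y))$. This is a multiplicative cocycle, and $Q_k\le4$ by the Koebe $\frac14$-theorem. Also $Q_1(y)\le1/\delta(\ell(y))$, because $\delta(y)\le|y|$. Fix $\kappa$ with $\max\{\frac12,|p|^{-1}\}<\kappa<1$. We claim that for each $y$ there is an $n\ge1$ such that $Q_n(y)\le\kappa^n$ and such that \eqref{infin} holds for $0\le k<n$, with $C$ independent of $y$. Cutting an orbit into such blocks then gives \eqref{infin} for all $k$.

If $\delta(\ell(y))\ge2$ we take $n=1$. Otherwise let $a_j$ be a point of $P$ nearest to $\ell(y)$, and set
$$
\eta=\frac{|\ell(y)-a_j|}{1+a_j}<\frac2{1+a_j}.
$$
Suppose first that $\eta\le\eta_0$, where $\eta_0$ is a small constant. By \eqref{koebe} we have $\delta(\ell^k(y))\lesssim\eta$ for $2\le k\le j+1$, and $|\ell^{j+1}(y)|\lesssim\eta$. It follows that $\delta(\ell^{j+2}(y))\ge\log(1/\eta)-C$, and so
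$$
Q_{j+2}(y)\le\frac4{\log(1/\eta)-C}\le\kappa^{j+2}.
$$
The last inequality holds for all large $j$ because $\log a_j$ grows faster than exponentially. For the finitely many remaining $j$ it holds by choice of $\eta_0$. We take $n=j+2$. For $2\le k\le j+1$ the left side of \eqref{infin} is at most $4\delta(\ell^k(y))\lesssim\eta\lesssim\kappa^k$. For $k\le1$ the inequality follows from $Q_k\le4$.

If instead $\eta>\eta_0$, the point $\ell(y)$ lies in a fixed compact subset of $Y$, on which $Q_k\lesssim|p|^{-k}$. Then $Q_n(y)\le4Q_{n-1}(\ell(y))\le\kappa^n$ for a fixed large $n$, and \eqref{infin} holds for $k<n$ since $Q_k\le4$.
\end{proof}

\section{Shadowing random backward orbits}

We call $t$ \emph{admissible} when it is transient and, in addition, $t>1$ in case (E) and \eqref{sum} holds in case (H). In this section and the next, $t$ is a fixed admissible exponent.

Since $G=g+LG$, there is a Markov chain $Z_0,Z_1,\dots,Z_\tau$ on $X$ which from $w$ moves to $z\in f^{-1}(w)$ with probability $|f'(z)|^{-t}G(z)/G(w)$, and stops at $w$ with probability $g(w)/G(w)$. Write $\mathbb P_w$ and $\mathbb E_w$ for probability and expectation when $Z_0=w$. For $f^n(z)=w$ we have
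$$
\mathbb P_w(\tau=n,\ Z_n=z)=g(z)\,|(f^n)'(z)|^{-t}/G(w).
$$
Thus $\tau$ is almost surely finite, and the distribution of $Z_\tau$ is $gM_w$, where
$$
M_w=\gamma_w/G(w).
$$
By Lemma \ref{harnack} c), the distributions of $\tau$ are tight when $w$ varies in a compact subset of $X$. We first estimate a single step of the chain.

\subsection{One step for the exponential function}

In this subsection we are in case (E). Set $F(r)=H(ir)$ for $r>0$. A point $z$ with $\delta(z)\gtrsim|z|$ is joined to $i|z|$ by a circular arc of bounded $q$-length. So Lemma \ref{harnack} gives
\begin{equation}\label{thick}
H(z)\asymp F(|z|)\asymp F(\delta(z))\qquad\text{when }\delta(z)\gtrsim|z| .
\end{equation}
In particular this holds for all $z\in\Omega$ outside the interiors of the discs $U_n$, $n\ge1$.

\begin{lemma}\label{slow}
$F(r)\le C\left(1+|\log(r/r')|\right)^CF(r')$ for all $r,r'>0$.
\end{lemma}
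\begin{proof}
Put $y_k=\pi/2+2\pi k$. Since $f'=f$ and $g(ir)=0$,
\begin{equation}\label{Fsum}
F(r)=\sum_{k\in\mathbb Z}G\left(\log(r/\lambda)+iy_k\right).
\end{equation}
As $\delta(z)\ge|\im z|$, the metric $q$ is dominated by the hyperbolic metrics of the upper and lower half-planes. The $k$'th points in the sums for $r$ and $r'$ are therefore at $q$-distance at most $2\log(1+|\log(r/r')|)$. Apply Lemma \ref{harnack} b) to each term.
\end{proof}

\begin{lemma}\label{cusp}
$H(w)\asymp F(\delta(w)/\Delta_n)$ for $w\in U_n\setminus\{a_n\}$, uniformly in $n\ge1$.
\end{lemma}
\begin{proof}
We divide the backward orbits of $w$ into three classes. Those which pass through $\psi_n(w)$ at the $n$'th step contribute $|\psi_n'(w)|^tG(\psi_n(w))$ to $G(w)$. By \eqref{koebe} and the $\frac14$-theorem,
$$
\delta(\psi_n(w))\asymp|\psi_n(w)|\asymp\delta(w)/\Delta_n .
$$
By \eqref{thick} their contribution to $H(w)$ is therefore $\asymp F(\delta(w)/\Delta_n)$.

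Those which follow the branches $\psi_{n,j}$ and end after fewer than $n$ steps end in the right half-plane, where $g$ vanishes.

The remaining ones pass through $\psi_{n,j}(w)+2\pi ik$ at the $j$'th step, for some $j\le n$ and some $k\ne0$. The image of $\psi_{n,j}+2\pi ik$ misses the real axis. Hence the corresponding inverse branches extend univalently to the disc $|z-a_n|<2r_n$ and omit $P$. Compare their values and derivatives at $w$ and at $w^*=a_n+ir_n$. Koebe's theorems show that their contribution to $G(w)$ is $\lesssim\gamma_{w^*}(K)$ for a fixed compact set $K\subseteq\Omega$, and $\gamma_{w^*}(K)\lesssim G(w^*)\asymp a_n^{-t}F(a_n)$. Altogether,
\begin{equation}\label{three}
F(\delta(w)/\Delta_n)\ \lesssim\ H(w)\ \lesssim\ F(\delta(w)/\Delta_n)+(\delta(w)/a_n)^tF(a_n).
\end{equation}

It remains to absorb the last term. By \eqref{Fsum},
$$
F(a_{n+1})=\sum_k|y_k|^{-t}H(a_n+iy_k).
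$$
Use \eqref{three} when $|y_k|\le r_n$ and \eqref{thick} when $|y_k|>r_n$. Since $t>1$, Lemma \ref{slow} then gives
$$
F(a_{n+1})\lesssim F(1/\Delta_n)+a_n^{1-t}F(a_n).
$$
The same lemma gives $F(a_n)\lesssim(1+|\log a_n|)^CF(1/\Delta_n)$, because $a_n\lesssim\Delta_n\lesssim a_n^2$. So $F(a_{n+1})\lesssim F(1/\Delta_n)$. In other words, $F(a_n)\lesssim F(a_n/\Delta_n)$ for all $n\ge1$. A last application of Lemma \ref{slow} yields
$$
(\delta(w)/a_n)^tF(a_n)\lesssim(\delta(w)/a_n)^tF(a_n/\Delta_n)\lesssim F(\delta(w)/\Delta_n).
$$
\end{proof}

\begin{lemma}\label{stepE}
$\mathbb E_w\left[\,q(Z_1^+,\ell(w^+))\,;\ \tau\ge1\right]\le C$ for all $w\in X$.
\end{lemma}
\begin{proof}
Write $z_0=\ell(w^+)=x+iy$ and $\rho=\delta(z_0)$. Up to a common complex conjugation, the preimages of $w$ are the points $z=z_0+2\pi ik$, $k\in\mathbb Z$. They satisfy $|\im z|\ge y$, and hence $\delta(z)\ge\rho$. Since $\delta(x+is)^2=\delta(x)^2+s^2$, integration along a vertical segment gives
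$$
q(z^+,z_0)\le\log(2\delta(z)/\rho).
$$
The line $\re z=x$ meets the interior of at most one disc $U_n$. On that disc $H\asymp F(\delta/\Delta_n)$, and on the rest of the line $H\asymp F(\delta)$. Both formulas hold at the boundary points. So Lemma \ref{slow} shows that $H(z)/H(z_0)$ and its reciprocal are $\lesssim(1+\log(\delta(z)/\rho))^C$.

There are $\gtrsim1+\rho$ preimages with $\delta(z)\le2\rho$, and for each of them $G(z)\asymp G(z_0)$. For $j\ge0$ there are $\lesssim2^j(1+\rho)$ preimages with $2^j\rho\le\delta(z)<2^{j+1}\rho$, and for each of them $G(z)\lesssim2^{-jt}(1+j)^CG(z_0)$. As $|f'|$ is constant on $f^{-1}(w)$, the probability of moving to $z$ is at most $G(z)/\sum_{f(z')=w}G(z')$. The expectation is therefore
$$
\lesssim\sum_{j\ge0}2^{j(1-t)}(1+j)^{C+1}<\infty .
$$
\end{proof}

\subsection{One step for hyperbolic functions}

\begin{lemma}\label{stepH}
In case (H), $\mathbb E_w\left[\,|Z_1^+-\ell(w^+)|\,;\ \tau\ge1\right]\le C$ for all $w\in X$.
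\end{lemma}
\begin{proof}
On $X=J$ we have $\delta(z)\asymp1+|z|$. Put $x=\log(e+|w|)$ and let $w_0$ and $\epsilon$ be as in \eqref{sum}. There is a path from $w_0$ to $w$ of $d$-length $\lesssim1+\log x$. So $x^{-C}\lesssim H(w)\lesssim x^C$ by Lemma \ref{harnack}. In particular $H(z)\lesssim(1+|z|)^{\epsilon/2}$ on $X$.

Lifting the path matches $f^{-1}(w_0)$ with $f^{-1}(w)$. By Lemma \ref{distortion}, applied to pieces of unit length, the matching changes $\delta(z)$ and $\delta(f(z))/|f'(z)|$ by factors between $cx^{-C}$ and $Cx^C$. The probability of moving from $w$ to $z$ is
$$
\left(\frac{\delta(w)}{\delta(z)|f'(z)|}\right)^t\frac{H(z)}{H(w)} .
$$
Hence \eqref{sum} gives $\mathbb E_w[(e+|Z_1|)^{\epsilon/2};\tau\ge1]\lesssim x^C$. By Jensen's inequality the variable
$$
R=\frac{\log(e+|Z_1|)}{1+\frac12\log x}
$$
satisfies $\mathbb E_w[R;\tau\ge1]\le C$. Since $f$ has finite order, $x\le(e+|Z_1|)^C$, and so $R\ge c>0$. Finally $Z_1^+-\ell(w^+)=\log R$, and $|\log R|\le R+C$.
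\end{proof}

\subsection{The shadowing estimate}

We return to both cases. Put $Y_n=Z_n^+$ for $n\le\tau$, and continue the sequence by $Y_n=\ell(Y_{n-1})$ for $n>\tau$.

\begin{prop}\label{shadow}
There is a $\kappa<1$ such that
$$
\mathbb E_w\left[D\left(\ell^k(Y_n),\ell^{k+n}(w^+)\right)\right]\le C\kappa^k
$$
for all $w\in X$ and all $k,n\ge0$.
\end{prop}
\begin{proof}
The distance is at most
$$
\sum_{j=1}^nD\left(\ell^{k+n-j}(Y_j),\ \ell^{k+n-j}(\ell(Y_{j-1}))\right),
$$
where the terms with $j>\tau$ vanish. In case (E) the $j$'th term has expectation $\lesssim\kappa^{k+n-j}$, by Lemma \ref{contract}, Lemma \ref{stepE} and the Markov property. In case (H) the same holds with $\kappa=\frac12$, by Lemma \ref{stepH}, since $\ell$ is $\frac12$-Lipschitz.
\end{proof}

\section{Classifying conformal measures}

For a point $z\in X$ whose orbit avoids $P$, define $\omega(z)$ by \eqref{omega} whenever the limit exists in $Y$. Because $\ell$ is a closed embedding, $\omega(z)$ exists if and only if $\omega(f(z))$ does, and then $\omega(z)=\ell(\omega(f(z)))$. The sets $\omega^{-1}(\xi)$, $\xi\in B$, are therefore disjoint completely invariant Borel sets. In case (H) the function $\omega$ is a variant of the potential of an escaping point used by Schleicher and Zimmer, \cite{SZ}.

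\begin{defn}
A $t$-conformal measure $m$ is \emph{attached} to $\xi\in B$ when it is concentrated on $\omega^{-1}(\xi)$ and
$$
\lim_{T\to\infty}\ \sup_{n\ge0}\ (gm)\left(\left\{z:\ D\left(f^n(z)^+,\ell^{-n}(\omega(z))\right)>T\right\}\right)=0 .
$$
\end{defn}

This property passes to conformal measures dominated by $m$. We use it in the following form. If $\xi=(\zeta_n)$ and $A\subseteq\{g>0\}$ is a compact set on which $\omega=\zeta_{-k}$, then
\begin{equation}\label{tight}
\lim_{T\to\infty}\ \sup_{n\ge-k}\ m\left(A\setminus f^{-(n+k)}(V_n(T))\right)=0 .
\end{equation}
By Lemma \ref{harnack} a), the measures $M_w$, $w\in X$, form a relatively compact set in the vague topology of measures on $X$.

\begin{lemma}\label{exist}
Let $w_j\to\infty$ in $X$ and $[w_j^+]\to\xi$. Assume that $M_{w_j}$ converges vaguely to $m$. Then $m$ is a $t$-conformal measure attached to $\xi$, and $\int g\,dm=1$.
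\end{lemma}
\begin{proof}
The last equality is clear. Choose $(\zeta_n)$ and $N_j$ for the sequence $w_j^+$ as in Lemma \ref{limits}. Proposition \ref{shadow} gives
\begin{equation}\label{lim}
\limsup_j\ \mathbb E_{w_j}\left[D\left(\ell^i(Y_{N_j-n}),\zeta_{n-i}\right)\right]\le C\kappa^i\qquad(n\in\mathbb Z,\ i\ge0).
\end{equation}

We show first that the distributions of $\tau-N_j$ are tight. The points $Y_n$ with $n\ge\tau$ lie in the closure $K_0$ of $\bigcup_{i\ge0}\ell^i((\supp g)^+)$, which is compact. Given $T$, use Lemma \ref{good} to choose $n$ such that $D(\zeta_n,K_0)>T$ and $V_n(T)$ is a compact subset of $\Omega$. For large $j$ it follows from \eqref{lim}, with $i=0$, that $D(Y_{N_j-n},\zeta_n)\le T$ with probability at least $1-C/T$. On this event $\tau>N_j-n$ and $Z_{N_j-n}\in V_n(T)$. The remaining lifetime from this compact set is tight, and hence so is $\tau-N_j$.

After passing to a subsequence we can assume that for every $k\in\mathbb Z$ the measures
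$$
\mathbb P_{w_j}\left(Z_\tau\in\,\cdot\ ,\ \tau=N_j+k\right)
$$
converge weakly to a measure $\mu_k$ on $\supp g$. By tightness, $gm=\sum_k\mu_k$. When $\tau=N_j+k$ and $-k\le n\le N_j$ we have $Y_{N_j-n}=f^{n+k}(Z_\tau)^+$. As $V_n(T)$ is closed, \eqref{lim} gives
\begin{equation}\label{mu}
\mu_k\left(\{z:\ f^{n+k}(z)\notin V_n(T)\}\right)\le C/T\qquad(n\ge-k).
\end{equation}
In view of Lemma \ref{good}, this implies that $\mu_k$-almost every orbit avoids $P$. For $n\ge\max\{0,-k\}$ the function $D(\ell^n(f^{n+k}(z)^+),\zeta_0)$ is non-negative and continuous on the open set $f^{-(n+k)}(\Omega)$. So \eqref{lim}, with $i=n$, gives
$$
\int D\left(\ell^n(f^{n+k}(z)^+),\zeta_0\right)d\mu_k(z)\le C\kappa^n .
$$
Summing over $n$ we see that the integrand tends to $0$ almost everywhere. Thus $\omega=\zeta_{-k}$ holds $\mu_k$-almost everywhere.

Next we check that $m$ is conformal. For $u\in C_c(f^{-1}(\Omega))$ we have $Lu\in C_c(\Omega)$ and $\int(u-Lu)\,d\gamma_w=u(w)$. Hence $\int u\,dm=\int Lu\,dm$, which means that \eqref{conf} holds for subsets of $f^{-1}(\Omega)$. In case (H) nothing more is needed. In case (E), an atom of $m$ in the countable set $\Omega\cap f^{-1}(P)$ would pull back to an atom in $\{g>0\}$ whose orbit meets $P$, and we have seen that there is no such atom. So $m$, extended by zero on $P$, satisfies \eqref{conf} on all of $\mathbb C$. It is then $2\pi i$-periodic, and therefore finite also near the points of $P$.

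The restriction of $m$ to the complement of $\omega^{-1}(\xi)$ satisfies \eqref{conf} and annihilates $g$, so it vanishes. Finally, by \eqref{mu} the supremum in the definition of attachment is at most $\sum_k\min\{\|\mu_k\|,C/T\}$, which tends to $0$ as $T\to\infty$.
\end{proof}

\begin{lemma}\label{unique}
Two $t$-conformal measures attached to the same $\xi\in B$ are proportional.
\end{lemma}
\begin{proof}
If not, Lemma \ref{lattice} provides mutually singular $t$-conformal measures $m$ and $m'$ attached to $\xi=(\zeta_n)$. Choose compact sets $A,A'\subseteq X\cap\{g>0\}$ on which $\omega$ takes constant values $\zeta_{-k}$ and $\zeta_{-k'}$, such that
$$
m(A)>0=m'(A),\qquad m'(A')>0=m(A').
$$
By \eqref{tight} there is a $T$ such that the sets $V_n=V_n(T)$ satisfy
$$
m\left(A\cap f^{-(n+k)}(V_n)\right)\ge\tfrac12m(A),\qquad m'\left(A'\cap f^{-(n+k')}(V_n)\right)\ge\tfrac12m'(A')
$$
for all large $n$. Let $I$ be the set from Lemma \ref{good}. For large $n\in I$ the numbers
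$$
b_n=\int_{V_n}\delta^{-t}\,dm,\qquad b_n'=\int_{V_n}\delta^{-t}\,dm'
$$
are finite and positive. By symmetry we can assume that $b_n\le b_n'$ for infinitely many $n\in I$.

Let $O$ be an open neighbourhood of $A$. The sets $V_n$, $n\in I$, have bounded $d$-diameter. So for large $n\in I$ Lemma \ref{distortion} gives
$$
\delta(w)^tL^{n+k}1_A(w)\le C\,\delta(w')^tL^{n+k}1_O(w')\qquad(w,w'\in V_n),
$$
where $C$ is independent of $n$ and $O$. Integrate over $V_n\times V_n$ with respect to the product of $\delta^{-t}m$ and $\delta^{-t}m'$. By \eqref{dual} we get
$$
b_n'\,m\left(A\cap f^{-(n+k)}(V_n)\right)\le C\,b_n\,m'(O).
$$
It follows that $m(A)\le2Cm'(O)$. Letting $O$ shrink to $A$ gives $m(A)=0$, a contradiction.
\end{proof}

\begin{thm}\label{class}
Let $t$ be admissible.
\begin{enumerate}
\item[1)] For every $\xi\in B$ there is a unique $t$-conformal measure $m_\xi$ which is concentrated on $\omega^{-1}(\xi)$ and satisfies $\int g\,dm_\xi=1$. It depends vaguely continuously on $\xi$.
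\item[2)] $M_w\to m_\xi$ vaguely on $X$ when $w\to\infty$ in $X$ and $[w^+]\to\xi$.
\item[3)] The map $\nu\mapsto\int_Bm_\xi\,d\nu(\xi)$ is a bijection from the non-zero finite Borel measures on $B$ onto the $t$-conformal measures.
\end{enumerate}
In particular the extremal $t$-conformal measures are the multiples of the measures $m_\xi$, and they are ergodic.
\end{thm}
\begin{proof}
By Lemmas \ref{limits}, \ref{exist} and \ref{unique}, there is for each $\xi\in B$ exactly one measure $m_\xi$ attached to $\xi$ with $\int g\,dm_\xi=1$, and 2) holds. Since every $\xi\in B$ occurs as a limit in 2), a diagonal argument shows that $\xi\mapsto m_\xi$ is continuous. In case (E) it makes no difference here whether the vague topology is taken on $X$ or on $\mathbb C$, by periodicity. It follows that the integrals in 3) are $t$-conformal measures.

Now let $m$ be any $t$-conformal measure. Choose an exhaustion $K_1\subseteq K_2\subseteq\cdots$ of $X$ by compact sets, with $X\cap\supp g\subseteq K_1$. Set
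$$
E_i=\{w\in K_i:\ f^n(w)\notin K_i\text{ for all }n\ge1\},\qquad\nu_i=G\,m|_{E_i}.
$$
By \eqref{leave}, the orbit of almost every point of $K_i$ visits $E_i$ exactly once. So for $u\in C_c(X)$ with support in $K_i$,
\begin{equation}\label{exit}
\int u\,dm=\sum_{n\ge0}\int u\cdot(1_{E_i}\circ f^n)\,dm=\int\left(\int u\,dM_w\right)d\nu_i(w).
\end{equation}
Taking $u=g$ we see that $\nu_i$ has total mass $\int g\,dm$. Almost every $w$ satisfies $f(w)\in X$, and then belongs to only finitely many $E_i$. Hence $\nu_i(K)\to0$ for every compact $K\subseteq X$. Along a subsequence, the images of the $\nu_i$ under $w\mapsto[w^+]$ therefore converge to a measure $\nu$ on $\mathbb T$, which is concentrated on $B$ by Lemma \ref{limits}.

Extend $\xi\mapsto\int u\,dm_\xi$ to a continuous function $\Phi$ on $\mathbb T$. By 2), the difference $\int u\,dM_w-\Phi([w^+])$ tends to $0$ as $w\to\infty$, and it is bounded. Passing to the limit in \eqref{exit} gives $m=\int_Bm_\xi\,d\nu(\xi)$.

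In any such representation $\nu$ is the image of $gm$ under $z\mapsto[\omega(z)]$, because $m_\xi$ is concentrated on $\omega^{-1}(\xi)$. This proves 3), the uniqueness in 1) and the description of the extremal measures. Extremal measures are ergodic, since the restriction of a conformal measure to a completely invariant set satisfies \eqref{conf}.
\end{proof}

In the language of potential theory, the theorem says that the Martin boundary is $B$ and that all its points are minimal.

\section{Conformal measures in the exponential and sine families}

We need the following theorem of Urba\'nski and Zdunik. Let $f(z)=\lambda e^z$, where either $\lambda>1/e$, \cite{UZ2}, or $f$ is hyperbolic, \cite{UZ1}; for the latter case see also \cite{MU}. Then the Hausdorff dimension $h$ of $J_r$ lies in $]1,2[$, and there is an $h$-conformal measure concentrated on $J_r$. Their measure is a probability measure on $\mathbb C/2\pi i\mathbb Z$, and we use its periodic lift.

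\begin{thm}\label{mainE}
Let $f(z)=\lambda e^z$ with $\lambda>1/e$.
\begin{enumerate}
\item[1)] For $t<h$ there is no $t$-conformal measure.
\item[2)] For $t=h$ there is exactly one, up to a scalar factor.
\item[3)] Let $t>h$. For every orbit $\xi\in B$ there is a $t$-conformal measure $m_\xi$ concentrated on $\omega^{-1}(\xi)$. It is unique up to a scalar factor, and ergodic. With the normalisation $\int g\,dm_\xi=1$, the map $\xi\mapsto m_\xi$ is a homeomorphism from $B$ onto the normalised extremal $t$-conformal measures. Every $t$-conformal measure equals $\int_Bm_\xi\,d\nu(\xi)$ for a unique finite measure $\nu$ on $B$.
\end{enumerate}
\end{thm}
\begin{proof}
Proposition \ref{critical} gives 1) and 2), and shows that every $t>h$ is transient. Since $h>1$, these exponents are admissible, and 3) follows from Theorem \ref{class}.
\end{proof}

\begin{cor}\label{leb}
Let $f(z)=\lambda e^z$ with $\lambda>1/e$. For Lebesgue almost every $z\in\mathbb C$ the limit $\omega(z)$ exists and lies in $\Lambda$. Up to Lebesgue null sets, the Borel sets $E$ with $f^{-1}(E)=E$ are exactly the sets
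$$
\{z:\ [\omega(z)]\in S\},
$$
where $S$ is a Borel subset of $B$.
\end{cor}
\begin{proof}
Lebesgue measure is $2$-conformal and $2>h$, so it has the form $\int_Bm_\xi\,d\nu(\xi)$. This gives the first assertion. If $f^{-1}(E)=E$, each $m_\xi$ is concentrated either on $E$ or on its complement, and we take $S=\{\xi:m_\xi(E)>0\}$. Conversely, the displayed sets are completely invariant.
\end{proof}

\begin{thm}\label{mainH}
Let $f$ be a hyperbolic transcendental entire function of finite order, and let $h$ be the Hausdorff dimension of $J_r$. Assume that $t>h$ or $t=2$, and that \eqref{sum} holds. Then the conclusions of Theorem \ref{class} hold with $B$ a circle.

When $f(z)=\lambda e^z$ is hyperbolic, $\lambda\in\mathbb C\setminus\{0\}$, this applies to every $t>h$. There is then exactly one $h$-conformal measure up to a scalar factor, and there are no $t$-conformal measures for $t<h$.
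\end{thm}
\begin{proof}
We must show that $t$ is transient. For a hyperbolic $f$, $w\in J$ and $t>h$, it is proved in \cite{BKZ1} that the sums over $f^{-n}(w)$ of the spherical derivative of $f^n$ to the power $-t$ decay exponentially in $n$. This implies that $G(w)<\infty$. For $t=2$, choose a small disc $U\subseteq\Omega$ about a non-periodic point in an attracting basin, such that the sets $f^{-n}(U)$ are disjoint. Then $\int_UG\,dx\,dy\le\int g\,dx\,dy<\infty$.

For $\lambda e^z$ the set $f^{-1}(w_0)$ is an arithmetic progression on which $f'$ is constant. So \eqref{sum} holds for all $t>1$. The assertions about $t\le h$ follow from Proposition \ref{critical}.
\end{proof}

\begin{cor}
Let $f(z)=\lambda\sin z$ be hyperbolic. Then $z\mapsto[\omega(z)]$ is defined Lebesgue almost everywhere on $J$, with values in the circle $B$. Up to null sets it generates the $\sigma$-algebra of completely invariant Borel subsets of $J$.
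\end{cor}
\begin{proof}
The Julia set has positive area by \cite{Mc}, so Lebesgue measure on $J$ is $2$-conformal. The set $f^{-1}(w_0)$ consists of two arithmetic progressions on which $|f'|$ is constant, so \eqref{sum} holds for $t=2$. Now use Theorem \ref{mainH} and argue as for Corollary \ref{leb}.
\end{proof}

\section{KMS weights and their type}

A conformal measure is quasi-invariant for the grand orbit relation, in which $z\sim z'$ when $f^n(z)=f^{n'}(z')$ for some $n,n'$. Recall that $r>0$ belongs to the \emph{ratio set} of an ergodic quasi-invariant measure when the following holds. For every set $A$ of positive measure and every $\epsilon>0$, there is a Borel injection from a subset of $A$ of positive measure into $A$, with graph in the relation, whose Radon--Nikodym derivative lies in $[re^{-\epsilon},re^\epsilon]$. It is enough to test subsets $A$ of a fixed set of positive measure. The measure is of type III$_1$ when the ratio set contains $]0,1[$. See \cite{FM}.

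\begin{prop}\label{type}
Let $f(z)=\lambda e^z$ with $\lambda>1/e$, and let $t>h$. Every measure $m_\xi$ is of type \emph{III}$_1$. In particular it has no atoms.
\end{prop}
\begin{proof}
Write $m=m_\xi$, and fix $0<r<1$ and $\epsilon>0$. It suffices to test compact sets $A\subseteq\{g>0\}$ of positive measure on which $\omega$ is constant. We index $\xi$ such that this constant is $\zeta_0$. By \eqref{tight} there is a $T$ such that the sets $A_n=A\cap f^{-n}(V_n(T))$ satisfy $m(A\setminus A_n)<rm(A)/8$ for all $n$. In the following $n\in I$ is large and $\delta_n=\delta(\zeta_n)$. By Lemma \ref{good} there are integers $j_n\asymp\delta_n$ with $2\pi j_n>\diam V_n(T)$.

For $z\in A_n$ and $0\le j\le j_n$, consider the vertical segment from $f^n(z)$ to $f^n(z)\pm2\pi ij$, where the sign is $+$ exactly when $\im f^n(z)\ge0$. Let $S_j(z)$ be the endpoint of its lift under $f^n$ starting at $z$. Then $S_j$ is injective, $f^{n+1}\circ S_j=f^{n+1}$, and the Radon--Nikodym derivative of $S_j$ is
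$$
R_j(z)=\left|(f^n)'(z)/(f^n)'(S_j(z))\right|^t .
$$
Along the segments $\delta\gtrsim\delta_n$. So $|\log R_{j+1}-\log R_j|\lesssim1/\delta_n$ by the Koebe distortion theorem, and the segments have bounded $q$-length. By Lemma \ref{distortion}, all the sets $S_j(A_n)$ lie in a neighbourhood $O_n$ of $A$, where $m(O_n\setminus A)\to0$.

By the choice of $j_n$, the set $S_{j_n}(A_n)$ is disjoint from $A_n$. For large $n$ we therefore have
$$
\int_{A_n}R_{j_n}\,dm\le m(O_n\setminus A_n)<rm(A)/4 .
$$
Hence $R_{j_n}<r$ on a subset of $A_n$ of measure at least $m(A)/2$, whereas $R_0=1$. Let $j$ run through the multiples of $\lfloor c\epsilon\delta_n\rfloor$ in $[0,j_n]$, with $c$ small. The number of these is at most some $N$ independent of $n$. At each point of the subset, one of them satisfies $|\log(R_j/r)|\le\epsilon$. So there are a single $j$ and a set $A'\subseteq A_n$ with $m(A')\ge m(A)/(2N)$ on which this inequality holds. For large $n$,
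$$
m(S_j(A'))\ge\frac{re^{-\epsilon}m(A)}{2N}>m(O_n\setminus A).
$$
Thus $S_j$ maps a subset of $A'$ of positive measure into $A$, as required.
\end{proof}

Let $\Gamma_f$ be the \'etale groupoid of the local homeomorphism $f:J\to J$, and let $\alpha$ be the one-parameter automorphism group of $C^*(\Gamma_f)$ defined by the potential $\log|f'|$. We refer to the last section of \cite{Th1} for the definitions. By Proposition 2.1, Proposition 3.1 and Lemma 3.2 in \cite{Th2}, the formula
$$
\varphi_m(u)=\int_Ju(z,0,z)\,dm(z),\qquad u\in C_c(\Gamma_f),
$$
gives a bijection between the $\beta$-conformal measures $m$ and the gauge invariant $\beta$-KMS weights $\varphi_m$ for $\alpha$.

\begin{thm}
Let $f(z)=\lambda e^z$, where either $\lambda>1/e$ or $f$ is hyperbolic.
\begin{enumerate}
\item[1)] For $\beta<h$ there is no gauge invariant $\beta$-KMS weight for $\alpha$.
\item[2)] For $\beta=h$ there is exactly one ray of such weights.
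\item[3)] For $\beta>h$ the cone of such weights is affinely isomorphic to the cone of non-zero finite measures on $B$. Here $B$ is a circle when $f$ is hyperbolic, and it is the space of orbits in $\Lambda$ when $\lambda>1/e$. In the latter case every extremal weight in this cone generates a factor of type \emph{III}$_1$.
\end{enumerate}
\end{thm}
\begin{proof}
Everything except the last sentence follows from Theorems \ref{mainE} and \ref{mainH}. Only the countably many preperiodic points have non-trivial isotropy in $\Gamma_f$, and they form a null set for $m_\xi$ by Proposition \ref{type}. The GNS representation of $\varphi_{m_\xi}$ therefore generates the von Neumann algebra of the grand orbit relation with the measure $m_\xi$. By Proposition \ref{type} and \cite{FM}, this is a factor of type III$_1$.
\end{proof}

\end{document}
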